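\documentclass[11pt]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\mc}{\mathcal}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\dv}{div}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Scal}{\mathrm{Scal}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\title{On the nonlinear stability of gravitating monopoles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the $SU(2)$ Einstein--Yang--Mills--Higgs equations with a positive cosmological constant in $3+1$ dimensions. For every Higgs self--coupling above the threshold at which static monopoles appear on de Sitter space, and for small gravitational and gauge couplings, we construct the static gravitating monopole and prove that it is asymptotically stable. No symmetry is imposed on the perturbations. The result is global: an open set of initial data on the three--sphere leads to causally geodesically complete spacetimes which converge to the monopole at exactly two points of future infinity and to de Sitter space at all others. In particular, the cosmic no--hair conjecture fails for this matter model, although no black holes form. The proof includes an analytic verification of mode stability in the whole range of the self--coupling.
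\end{abstract}

\maketitle

\section{Introduction}
Gravitating monopoles are static critical points of the action
$$ \int_M \left[\frac{\Scal-6}{2\kappa}-\frac14 F_{\mu\nu}\cdot F^{\mu\nu}-\frac12 D_\mu\phi\cdot D^\mu\phi-V(\phi)\right]d\mathrm{vol}_g,\qquad V(\phi)=\frac\lambda4(|\phi|^2-1)^2. $$
Here $(M,g)$ is a Lorentzian four--manifold, the Higgs field $\phi$ and the one--form $A$ take values in $\mathfrak{su}(2)=(\R^3,\times)$, and
$$ D_\mu\phi=\partial_\mu\phi+qA_\mu\times\phi,\qquad F_{\mu\nu}=\partial_\mu A_\nu-\partial_\nu A_\mu+qA_\mu\times A_\nu. $$
We use units in which the cosmological constant is $3$ and the vacuum value of $|\phi|$ is $1$. Three parameters remain: the self--coupling $\lambda$, the gravitational coupling $\kappa$ and the gauge coupling $q$. The field equations are
\begin{equation}\label{eq:main}
\Ric-\tfrac12\Scal\, g+3g=\kappa\mc T,\qquad D^\mu F_{\mu\nu}=q\,\phi\times D_\nu\phi,\qquad D^\mu D_\mu\phi=V'(\phi),
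\end{equation}
where
$$ \mc T_{\mu\nu}=F_{\mu\alpha}\cdot F_\nu{}^\alpha+D_\mu\phi\cdot D_\nu\phi-g_{\mu\nu}\left(\tfrac14F_{\alpha\beta}\cdot F^{\alpha\beta}+\tfrac12D_\alpha\phi\cdot D^\alpha\phi+V(\phi)\right). $$
This tensor satisfies the dominant energy condition. Each $O\in O(3)$ defines an \emph{internal symmetry} $(A,\phi)\mapsto((\det O)OA,O\phi)$.

Two questions about the long time behavior of solutions meet in this model. The first is whether a self--gravitating soliton, that is, a nontrivial static solution with a regular center, can attract all nearby solutions. The second is whether a positive cosmological constant erases all local structure. The cosmic no--hair conjecture \cite{GH} asserts that it does. In the formulation of Andr\'easson and Ringstr\"om \cite{AR}, a generic solution which is future causally geodesically complete should approach de Sitter space in the past of every future inextendible causal curve.

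We recall the work that is closest to ours. The no--hair conjecture is known for homogeneous solutions under energy conditions \cite{Wald} and for Gowdy symmetric Vlasov matter \cite{AR}. Without symmetry, the stability of de Sitter space was proved by Friedrich in vacuum and with Yang--Mills fields \cite{Fr86,Fr91}, and by Ringstr\"om for scalar fields near a positive nondegenerate minimum of the potential \cite{Ri}. Hintz and Vasy \cite{HV} proved the stability of slowly rotating Kerr--de Sitter black holes. In all these results the final state is a vacuum solution.

Much less is known about solitons. Those of the Einstein--Yang--Mills equations \cite{BM} are unstable \cite{SZ}. The natural candidates for stability are the 't Hooft--Polyakov monopole \cite{tH,Po} and its ungauged version ($q=0$), the global monopole \cite{BaV}. Their gravitating counterparts have been computed numerically \cite{BFM,ML,BHRS}; see \cite{Ol} for an existence proof in the asymptotically flat case with $\lambda=0$. Basu and Vilenkin \cite{BV} found that static global monopoles exist on de Sitter space if the core is small enough compared with the horizon, while thicker defects are expected to inflate \cite{Vi}. The stability of global monopoles under nonspherical perturbations has been debated since Goldhaber \cite{Go} observed that their gradient energy can be pushed towards one direction at no cost. On Minkowski space the linear problem is studied in \cite{Gu,AU}, and with gravity there are numerical studies of spherical \cite{ML} and polar \cite{WT} modes. We know of no earlier proof of nonlinear asymptotic stability without symmetry for any self--gravitating soliton.

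In this paper we give such a proof for the weakly coupled monopole. It also yields an open set of counterexamples to the no--hair conjecture.

\subsection{The main result}
We write the expanding half of de Sitter space as
$$ g_{\mathrm{dS}}=-dt^2+|dy-y\,dt|^2,\qquad (t,y)\in\R\times\R^3, $$
and set $\rho=|y|$, $\omega=y/\rho$. The cosmological horizon is $\rho=1$. The \emph{vacua} $(g_{\mathrm{dS}},0,n)$, $n\in\Sp^2$, solve Eq.~\eqref{eq:main} for all couplings. For $\kappa=q=0$ and $\Phi(y)=f(\rho)\omega$, the triple $(g_{\mathrm{dS}},0,\Phi)$ is a solution if
\begin{equation}\label{eq:f}
\big((1-\rho^2)\rho^2f'\big)'=\big(2+\lambda\rho^2(f^2-1)\big)f .
\end{equation}
For $\lambda>4$, Lemma \ref{lem:f} provides a positive solution for which $\Phi$ is smooth on $\R^3$, and we fix it once and for all.

The monopole extends to the whole of de Sitter space. If $\gamma_0$ is the round metric on $\Sp^3\subset\R^4$, then
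\begin{equation}\label{eq:ref}
g=-dt^2+\cosh^2t\;\gamma_0,\qquad A=0,\qquad \phi=\Phi\big(\cosh t\,(x_1,x_2,x_3)\big)
\end{equation}
solves Eq.~\eqref{eq:main} with $\kappa=q=0$. It has a monopole at the north pole and an antimonopole at the south pole. We call \eqref{eq:ref} the \emph{reference solution} and its data at $t=0$ the \emph{reference data}. Initial data always consist of a metric, a second fundamental form, a gauge potential, an electric field, a Higgs field and its covariant normal derivative.

\begin{definition}
Consider a solution on $\R\times\Sp^3$ with metric $g=-dt^2+\gamma(t)$, and a point $x\in\Sp^3$. The solution \emph{approaches} a $t$--independent solution $(g_*,A_*,\phi_*)$ \emph{along $x$} if there are a chart $x'$ around $x$, invertible matrices $L(t)$, an internal symmetry and $c>0$ with the following property. In the coordinates $t$ and $y=L(t)(x'-x)$, and after applying the symmetry, the difference of the two solutions and its derivatives up to order two are $O(e^{-ct})$ as $t\to\infty$, uniformly for $|y|\le2$.
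\end{definition}

\begin{theorem}\label{thm:main}
Let $\lambda>4$. There exist an integer $\ell$ and numbers $\varepsilon,\varepsilon'>0$ such that the following holds for all $\kappa,q\in[0,\varepsilon']$.
\begin{enumerate}
\item[(i)] Eq.~\eqref{eq:main} has a smooth, $t$--independent, spherically symmetric solution $(g_*,A_*,\phi_*)$ on $\R\times\{|y|<3\}$ with
$$ \phi_*=f_*(\rho)\,\omega,\qquad A_*=\alpha_*(\rho)\,\omega\times d\omega . $$
It is static inside a cosmological horizon near $\rho=1$, and it tends to $(g_{\mathrm{dS}},0,\Phi)$ in $C^2$ as $(\kappa,q)\to0$.
\item[(ii)] The set of smooth initial data on $\Sp^3$ which satisfy the constraint equations and have $C^\ell$ distance less than $\varepsilon$ from the reference data is nonempty.
\item[(iii)] The maximal globally hyperbolic development of any such data is of the form $(\R\times\Sp^3,-dt^2+\gamma(t))$ and is causally geodesically complete. There are two points $x^+\neq x^-$ in $\Sp^3$ such that the solution approaches $(g_*,A_*,\phi_*)$ along $x^+$ and $x^-$, and approaches a vacuum along every other point. The same holds as $t\to-\infty$.
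\end{enumerate}
\end{theorem}

We add some comments.
\begin{itemize}
\item Every future inextendible causal curve has a limit point $x\in\Sp^3$, and at late times its causal past lies in the region $|y|\le2$ attached to $x$ (Section \ref{sec:proof}). The theorem therefore describes everything that any observer sees at late times.
\item Let $\kappa>0$. The energy density with respect to any unit timelike vector is at least $V(\phi)$, which tends to $\lambda/4$ along the geodesics $\R\times\{x^\pm\}$. Moreover, $g_*$ is not Einstein for any cosmological constant, since its Ricci tensor is positive on null vectors at the center. Hence the conclusion of the no--hair conjecture fails on a nonempty open set of data with complete developments. It is anticipated in \cite{AR} that some matter models have to be excluded from the conjecture, and the theorem shows that \eqref{eq:main} is one of them. The Higgs potential violates the strong energy condition assumed in \cite{Wald}.
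\item The range of $\lambda$ is optimal: for $\lambda\le4$, Eq.~\eqref{eq:f} has no nontrivial regular solution on $[0,1]$.
\item The case $q=0$ includes the global monopole. In the present setting, Goldhaber's deformation thus does not lead to an instability.
\item The constants $\varepsilon$ and $\varepsilon'$ depend on $\lambda$ and are not explicit. We make no claim about strong coupling or about a vanishing cosmological constant.
\end{itemize}

\subsection{Outline of the proof}
We use Gaussian coordinates and a parallel orthonormal frame. In this gauge the Einstein equations imply a symmetric hyperbolic system, as shown by Fournodavlos and Smulevici \cite{FS}. We adjust the multiple of the Hamiltonian constraint in that system so that all connection coefficients are damped. Around each comoving geodesic we then rescale the spatial coordinates by the frame itself. This gives an autonomous equation on a fixed ball, in which the gravitational field has no growing or stationary modes, not even gauge modes.

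The linearized flow is a semigroup on a Sobolev space over this ball. Its essential spectrum is stable because the expansion damps high derivatives, an effect which also underlies \cite{Va,Wa}. An energy identity reduces the eigenvalue problem to the second variation of the static energy. We prove for every $\lambda>4$ that this form has index three and nullity three. The only nondecaying modes are then the internal rotations and the translations of the monopole. The latter grow like $e^t$.

For wave equations in a backward light cone, a symmetry mode of this kind can be removed by adjusting the vertex of the cone \cite{Do}. Here the vertex is a point of future infinity, and we adjust it in discrete steps. We evolve for a long time $T$, move to a nearby geodesic and apply an internal rotation. Each step halves the distance to the monopole. The same step near the vacua controls the rest of the spacetime, and its spherically symmetric version produces the static solution.

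\subsection{Notations and conventions}
We write $\B_r$ for the ball of radius $r$ in $\R^3$ and $\|\cdot\|_m$ for the norm of $H^m$ on a ball that is specified in the context. Latin indices run from $1$ to $3$ and are summed when repeated. The traceless part of a matrix is marked by $\circ$, and $u*v$ denotes a bilinear expression with constant coefficients. The number $\lambda>4$ is fixed, and all constants may depend on it.

\section{The linear perturbation theory}

\subsection{The monopole on de Sitter space}
The wave operator of $g_{\mathrm{dS}}$ is
\begin{equation}\label{eq:box}
\Box=-\partial_t^2-(2y\cdot\nabla+3)\partial_t+\Delta_*,\qquad \Delta_*=\dv\big((I-yy^{\mathsf T})\nabla\,\cdot\,\big).
\end{equation}
The operator $\Delta_*$ is also the Laplacian of $\Sp^4\subset\R^3\times\R^2$ on functions of $y\in\R^3$. Likewise, it is the wave operator of the de Sitter hyperboloid on functions of three spacelike ambient coordinates. Eq.~\eqref{eq:f} says that $\Delta_*\Phi=V'(\Phi)$, which explains why \eqref{eq:ref} is a solution.

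\begin{lemma}\label{lem:f}
Eq.~\eqref{eq:f} has a solution which is positive on $(0,\infty)$, such that $\Phi$ is smooth on $\R^3$ and $f'(0)>0$. As $\rho\to\infty$, we have $f\to1$ and $(\rho\partial_\rho)^jf\to0$ for all $j\ge1$.
\end{lemma}

\begin{proof}
Minimize $\int_{\Sp^4}\frac12|\nabla\phi|^2+V(\phi)$ among the $H^1$ maps which are $O(3)$--equivariant and $O(2)$--invariant. These are of the form $f(\rho)\omega$. Replacing $f$ by $\min\{|f|,1\}$, we obtain a minimizer with $0\le f\le1$. It is nonzero, because $-\Delta_*y=4y$ and $\lambda>4$ show that small multiples of $y$ have less energy than $0$. By symmetric criticality and elliptic regularity it is an analytic solution on $\Sp^4$. Hence $\Phi$ is analytic on $\overline{\B_1}$. A zero of $f$ in $(0,1)$ would be a double zero and would force $f\equiv0$. The Frobenius indices are $\{1,-2\}$ at $\rho=0$ and $\{0,0\}$ at $\rho=1$, so $f'(0)=0$ or $f(1)=0$ would also force $f\equiv0$.

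Continue $f$ to $\rho>1$ and set $J=\frac12(\rho^2-1)f'^2+\rho^{-2}f^2+\frac\lambda4(f^2-1)^2$. Then
$$ J'=-(3\rho-2\rho^{-1})f'^2-2\rho^{-3}f^2\le0, $$
and $J(1)<\lambda/4$ because $\lambda(2-f(1)^2)>4$. Thus $f$ exists for all $\rho$ and stays in a compact subset of $(0,\infty)$. In the variable $s=\log\rho\ge1$, the derivative $f_s$ is bounded and square integrable, and
$$ f_{ss}+3f_s+\lambda(f^2-1)f=e^{-2s}(f_{ss}+f_s-2f). $$
All $s$--derivatives are therefore bounded. It follows that $f_s\to0$, and then by interpolation that all higher derivatives tend to zero. The equation now gives $f\to1$.
\end{proof}

Conversely, a nontrivial regular solution of Eq.~\eqref{eq:f} gives a map $\Phi$ of mean zero on $\Sp^4$ with $4\int|\Phi|^2\le\int|\nabla\Phi|^2<\lambda\int|\Phi|^2$. So the condition $\lambda>4$ is necessary.

For large $\lambda$ we need more information about the shape of $f$. Put $\nu=\rho f'/f$.

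\begin{lemma}\label{lem:shape}
Let $\lambda\ge\frac{13}2$. On $[0,1]$ the function $\nu$ is nonincreasing, $0<\nu\le(1+\frac12\rho^2)^{-1}$, and $f''\le0$.
\end{lemma}

\begin{proof}
For a positive comparison function $\bar f$ define $\Theta$ by $((1-\rho^2)\rho^2\bar f')'=(2-\rho^2\Theta)\bar f$. The quotient $\chi=f/\bar f$ satisfies
$$ \big((1-\rho^2)\rho^2\bar f^2\chi'\big)'=\lambda\rho^2f\bar f^3(\chi^2-\Gamma),\qquad \Gamma=\frac{\lambda-\Theta}{\lambda\bar f^2}. $$
For the choices of $\bar f$ below, the expression $(1-\rho^2)\rho^2\bar f^2\chi'$ vanishes at $0$ and $1$. It therefore vanishes at both ends of any maximal subinterval of $(0,1)$ on which $\chi'<0$. Such an interval contains points $\rho_1<\rho_2$ at which the derivative of this expression is negative and positive, respectively. Then
$$ \Gamma(\rho_1)>\chi(\rho_1)^2>\chi(\rho_2)^2>\Gamma(\rho_2), $$
so $\Gamma'<0$ somewhere in the interval. In the same way, $\Gamma'>0$ somewhere in each maximal interval on which $\chi'>0$.

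For $\bar f=1$ the function $\Gamma=1-2/(\lambda\rho^2)$ is increasing. Hence $\nu\ge0$.

Next let $\bar\nu=(1+\frac12\rho^2)^{-1}$ and $\bar f=\rho\bar\nu^{1/2}$. Then $\rho\bar f'/\bar f=\bar\nu$, $\bar f^2=2(1-\bar\nu)$ and $\Theta=\frac92\bar\nu^2+2\bar\nu$. The function
$$ 2\lambda\Gamma=\frac{\lambda-\frac{13}2}{1-\bar\nu}+\frac92(1+\bar\nu)+2 $$
is decreasing in $\rho$. Hence $\chi'\le0$, that is, $\nu\le\bar\nu$.

Finally let $\bar f=\rho^\theta$ with $0<\theta<1$. Then $\chi'$ has the sign of $\nu-\theta$, and $\Gamma'$ has the sign of the decreasing function
$$ (1+\theta)(2-\theta-\theta^2)-\theta(\lambda-3\theta-\theta^2)\rho^2 . $$
So $\nu-\theta$ cannot pass from negative to positive values. As $\theta$ is arbitrary, $\nu$ is nonincreasing, and $\rho^2f''=(\rho\nu'+\nu^2-\nu)f\le0$. If $\nu(1)$ were zero, then differentiating Eq.~\eqref{eq:f} at $\rho=1$ would give $f''(1)=f(1)>0$. Thus $\nu>0$.
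\end{proof}

\subsection{The second variation}
Let $\mc H=-\Delta_*+V''(\Phi)$. This operator is symmetric on $C^2(\overline{\B_1},\R^3)$ without boundary conditions, and its quadratic form is
$$ Q(\psi)=Q_0(\psi)+2\lambda\int_{\B_1}f^2(\psi\cdot\omega)^2,\quad Q_0(\psi)=\int_{\B_1}(1-\rho^2)|\partial_\rho\psi|^2+\frac{|\nabla_\omega\psi|^2}{\rho^2}+\lambda(f^2-1)|\psi|^2 . $$
Rotating and differentiating the equation for $\Phi$ gives, for $v\in\R^3$,
\begin{equation}\label{eq:sym}
\mc H(v\times\Phi)=0,\qquad \mc H\,\partial_i\Phi=-(2y\cdot\nabla+4)\partial_i\Phi .
\end{equation}
We shall factor out positive solutions, as is done for Euclidean hedgehogs in \cite{INSZ}. In contrast to that setting, the translations are negative directions of $Q$, and we have to bound a second eigenvalue. For this we use a Poincar\'e inequality, proved by the test function method of \cite{CW}.

\begin{lemma}\label{lem:poincare}
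Let $\beta\in C^1[0,1]$. If $\lambda\ge\frac{13}2$ and $\int_0^1f^2\beta=0$, then $\int_0^1(1-\rho^2)f^2\beta'^2\ge6\int_0^1f^2\beta^2$. If $\int_0^1\rho^2\beta=0$, then $\int_0^1(1-\rho^2)\rho^2\beta'^2\ge10\int_0^1\rho^2\beta^2$.
\end{lemma}

\begin{proof}
Let $\mu$ be the probability measure proportional to $f^2d\rho$, and let $a=\int\rho^2d\mu$. For $r<s$ we have $(\beta(s)-\beta(r))^2\le(s^2-r^2)\int_r^s\beta'^2/(2\rho)$. Integration over $r<s$ gives
$$ \int\beta^2d\mu\le\int_0^1\frac{\beta'(\rho)^2}{2\rho}\int_\rho^1(r^2-a)\,d\mu(r)\,d\rho . $$
On the other hand,
$$ 2\rho(1-\rho^2)f(\rho)^2=\int_\rho^1\big[6r^2-2-4(1-r^2)\nu(r)\big]f(r)^2dr . $$
The square bracket minus $6(r^2-a)$ has $\mu$--mean zero, and it is nondecreasing by Lemma \ref{lem:shape}. Its integral over $[\rho,1]$ is therefore nonnegative. This proves the first inequality. If $f$ is replaced by $\rho$, the bracket equals $10(r^2-a)$, which proves the second.
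\end{proof}

\begin{proposition}\label{prop:Q}
There is a subspace $\mc S\subset C^2(\overline{\B_1},\R^3)$ of codimension three on which $Q\ge0$. If $\psi\in\mc S$ and $Q(\psi)=0$, then $\psi=v\times\Phi$ for some $v\in\R^3$.
\end{proposition}

\begin{proof}
By Eq.~\eqref{eq:f} and an integration by parts,
$$ Q_0(\psi)=\int_{\B_1}(1-\rho^2)f^2\big|\partial_\rho(\psi/f)\big|^2+\frac{|\nabla_\omega\psi|^2-2|\psi|^2}{\rho^2}. $$
Suppose that $\psi$ has mean zero on every sphere. Then $Q(\psi)\ge Q_0(\psi)\ge0$. If $Q(\psi)=0$, then $\psi=fM\omega$ with a constant matrix $M$, and $\omega\cdot M\omega=0$. Thus $\psi=v\times\Phi$.

If $\lambda\le10$, let $\mc S=\{\psi:\int_{\B_1}\psi=0\}$ and denote by $\bar\psi(\rho)$ the spherical mean of $\psi$. We have $Q_0(\psi)=Q_0(\bar\psi)+Q_0(\psi-\bar\psi)$, and Lemma \ref{lem:poincare} gives $Q_0(\bar\psi)\ge\lambda\int f^2|\bar\psi|^2$. The assertion follows.

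Now let $\lambda>10$. The form $Q$ is invariant under the action $\psi\mapsto O\psi(O^{-1}\cdot)$ of $O(3)$. The isotypic component of the standard representation consists of the sums over $i=1,2,3$ of fields
$$ u(\rho)\,\omega_i\omega+w(\rho)(\mathbf e_i-\omega_i\omega), $$
where $\mathbf e_i$ is the standard basis and $u,w$ depend on $i$. The three summands are $Q$--orthogonal to each other and to all other isotypic components. Fields in the other components have spherical mean zero and are covered by the first paragraph. It thus suffices to show that one linear condition makes $Q$ positive definite on a single summand. There $Q$ equals $\frac{4\pi}3$ times
$$ I=\int_0^1(1-\rho^2)\rho^2(u'^2+2w'^2)+4(u-w)^2+\lambda\rho^2(3f^2-1)u^2+2\lambda\rho^2(f^2-1)w^2 . $$
The field $\partial_i\Phi$ has the positive components $u_0=f'$ and $w_0=f/\rho$, with $u_0=\nu w_0$. Eq.~\eqref{eq:sym} reads
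\begin{align*}
-\big((1-\rho^2)\rho^2u_0'\big)'+\big(4+\lambda\rho^2(3f^2-1)\big)u_0&=\big(4\nu^{-1}-4\rho^2-2\rho^3f''/f'\big)u_0,\\
-\big((1-\rho^2)\rho^2w_0'\big)'+\big(2+\lambda\rho^2(f^2-1)\big)w_0&=\big(2\nu-2(1+\nu)\rho^2\big)w_0 .
\end{align*}
We factor $u_0$ out of $u$ and write $w=w_0\beta$. There are no boundary terms. Discarding the term with $(u/u_0)'$ and using $f''\le0$, we obtain
\begin{align*}
I&\ge\int_0^12(1-\rho^2)f^2\beta'^2+4(\nu^{-1}-\rho^2)u^2-8uw+4\big(\nu-(1+\nu)\rho^2\big)w^2\\
&=\int_0^12(1-\rho^2)f^2\beta'^2+4(\nu^{-1}-\rho^2)\Big(u-\frac{\nu w}{1-\nu\rho^2}\Big)^2-4\Big(1+\nu+\frac{\nu^2}{1-\nu\rho^2}\Big)f^2\beta^2 .
\end{align*}
The upper bound in Lemma \ref{lem:shape} gives
$$ \nu+\frac{\nu^2}{1-\nu\rho^2}\le\frac{2-\rho^2/2}{1-\rho^4/4}<2\qquad(0<\rho<1). $$
If we impose $\int_0^1f^2\beta=0$, then Lemma \ref{lem:poincare} shows that $I\ge0$, with equality only for $\beta=u=0$.
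\end{proof}

\subsection{First order formulation}\label{sec:first}
Smooth data on $\Sp^3$ which satisfy the constraints have a smooth local development, unique up to diffeomorphisms and gauge transformations \cite{CB}. For a short time we can write $g=-dt^2+\gamma(t)$ and arrange that $A(\partial_t)=0$. We call this the \emph{Gaussian gauge}.

We cover $\Sp^3$ by two equally oriented stereographic charts centered at the poles. We fix an orthonormal frame for $\gamma_0$ which near each pole is the normalized coordinate frame. For general data we orthonormalize this frame, and we extend it by parallel transport along $\partial_t$. With the resulting frame $e_a$, set
\begin{gather*}
K_{ab}=g(\nabla_{e_a}\partial_t,e_b),\qquad k=K-I,\qquad \epsilon_{bcd}N_{ad}=g(\nabla_{e_a}e_b,e_c),\\
A_a=A(e_a),\quad E_a=F(\partial_t,e_a),\quad B_a=\tfrac12\epsilon_{abc}F(e_b,e_c),\quad p_0=\partial_t\phi,\quad p_a=D_{e_a}\phi .
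\end{gather*}
We write $(\curl N)_{ab}=\epsilon_{acd}\,e_c(N_{db})$, and similarly for the other fields. Bars denote quantities intrinsic to the slices. The structure equations and the Gauss--Codazzi equations give (see \cite[Section 2]{FS})
\begin{gather*}
\partial_te_a=-K_{ab}e_b,\qquad \partial_tK_{ab}=-\overline{\Ric}_{ab}-(\tr K)K_{ab}+\Ric_{ab},\\
\partial_tN_{ab}=\epsilon_{bcd}\bar\nabla_cK_{da}-K_{ac}N_{cb},\qquad \overline{\Ric}=\sym\curl N-(\tr\curl N)I+N*N .
\end{gather*}

Let $\approx$ denote equality up to a polynomial in the undifferentiated fields, each term of which contains a factor $\kappa$ or $q$ or is quadratic in $(k,N,A,E,B)$. The antisymmetric part of $\epsilon_{bcd}\bar\nabla_cK_{da}$ is dual to a multiple of $\bar\nabla_a\tr K-\bar\nabla_bK_{ab}$. By the momentum constraint it is $\approx0$. The Hamiltonian constraint says that $\overline{\Scal}+4\tr k\approx0$. We add $\frac54$ times this expression to the right side of $\partial_t\tr k\approx-\overline{\Scal}-6\tr k$, and use $\overline{\Scal}\approx-2\tr\curl N$. Together with the matter equations this yields
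\begin{equation}\label{eq:sys}
\begin{aligned}
\partial_tk^\circ&\approx-(\sym\curl N)^\circ-3k^\circ, &\qquad \partial_tA&\approx E-A,\\
\partial_t\tr k&\approx-\tfrac12\tr\curl N-\tr k, & \partial_tE&\approx-\curl B-2E,\\
\partial_tN&\approx\curl k-N, & \partial_tB&\approx\curl E-2B,\\
\partial_tp_0&\approx e_a(p_a)+N*p-(3+\tr k)p_0-V'(\phi), & \partial_t\phi&=p_0,\\
\partial_tp_a&\approx e_a(p_0)-p_a-k_{ab}p_b .
\end{aligned}
\end{equation}
The principal part has the form $\mc A^ae_a$ with constant matrices $\mc A^a$. We use the norm $(|k^\circ|^2+\frac23(\tr k)^2)^{1/2}$ for $k$ and the Euclidean norm for all other components. Then the $\mc A^a$ are symmetric and $|\mc A^a\xi_a|\le|\xi|$.

Together with the equation for $e_a$, Eq.~\eqref{eq:sys} is a symmetric hyperbolic system. Suppose that its unknowns remain bounded in $C^1$ on a finite time interval. Then they remain bounded in all $C^j$ and the frame does not degenerate. Their limits at the final time are smooth data satisfying the constraints, so the solution of Eq.~\eqref{eq:main} continues in the Gaussian gauge. The usual energy estimates also give continuous dependence on the data and the couplings on compact time intervals.

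We refer to a point $x\in\Sp^3$, or to the geodesic $\R\times\{x\}$, as an \emph{observer}. Let $x'$ be the chart centered at a pole nearest to $x$. Let $L(t)$ be the inverse of the matrix with columns $e_a(t,x)$, so that $L'=K(t,x)L$. We introduce
$$ y=L(t)(x'-x),\qquad h_a^i=e_a(y^i). $$
Then $h(t,0)=I$. The derivative $\partial_t$ at fixed $x'$ becomes $\partial_t+(y+k(t,0)y)\cdot\nabla$, and it maps $h_a$ to
$$ k(t,0)h_a-k_{ab}h_b-(h_a(t,0)-\mathbf e_a). $$
The last term is zero. We include it so that the condition $h(t,0)=I$ need not be built into the function space. The \emph{state} of the observer $x$ is $U=U_x=(h,k,N,A,E,B,\phi,p_0,p)$, regarded as a function of $(t,y)$. It satisfies an autonomous equation
\begin{equation}\label{eq:red}
\partial_tU+(y+k(t,0)y)\cdot\nabla U=\mc A^ah_a\cdot\nabla U+\mc G\big(U,U(t,0),\kappa,q\big)
\end{equation}
with a polynomial $\mc G$. The metric is recovered from
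\begin{equation}\label{eq:metric}
g=-dt^2+\big|h^{-1}(dy-K(t,0)y\,dt)\big|^2 .
\end{equation}
Suppose that an observer $\tilde x$ uses the same chart and has position $y=z$ at time $t$. With $M=h(t,z)$ we then have $\tilde L=M^{-1}L$ and
\begin{equation}\label{eq:recenter}
U_{\tilde x}(t,y)=U_x(t,z+My),
\end{equation}
except that the component $h$ is in addition multiplied by $M^{-1}$.

For $\kappa=q=0$, Eq.~\eqref{eq:red} has the stationary solution
$$ U_0=(I,0,0,0,0,0,\Phi,y\cdot\nabla\Phi,\nabla\Phi). $$
Replacing $\Phi$ by a constant $n\in\Sp^2$ gives the states of the vacua, which are stationary for all couplings. \emph{From now on $Y$ denotes either $U_0$ or a vacuum state.}

\subsection{Operator formulation and linear stability}
Let $U$ and $U'$ solve Eq.~\eqref{eq:red} with couplings $(\kappa,q)$ and $(\kappa',q')$, and put $\Delta=|\kappa-\kappa'|+|q-q'|$. The difference $W=U-U'$ satisfies
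\begin{equation}\label{eq:diff}
\partial_tW+(y+k(t,0)y)\cdot\nabla W-\mc A^ah_a\cdot\nabla W=M_1W+M_2W(t,0)+\mc R .
\end{equation}
Here $h$ and $k$ belong to $U$. The matrices $M_j$ are polynomials in $y$, the couplings, $U$, $U'$, $\nabla U'$ and the values of $U,U'$ at the origin. The source $\mc R$ is $O(\Delta)$. For $U=U'=Y$, zero couplings and $\mc R=0$, Eq.~\eqref{eq:diff} is the linearization at $Y$.

We consider Eq.~\eqref{eq:diff} on regions $\{0\le t\le t_1,\ |y|\le r(t)\}$, where $r$ is one of
$$ r_1(t)=\tfrac12(3+e^t),\qquad r_2(t)=\min\{r_1(t),3\},\qquad r_3(t)=3 . $$
Norms at time $t$ are taken on $\B_{r(t)}$. Note that $r_1(0)=r_2(0)=2$.

\begin{lemma}\label{lem:energy}
There is $m_0\ge6$ such that for all $m\ge m_0$ and $t_1>0$ there are $\delta,C>0$ with the following property. Assume that the couplings, $\|U(t)-Y\|_m$ and $\|U'(t)-Y\|_{m+1}$ are at most $\delta$ for $t\le t_1$. Then every solution of Eq.~\eqref{eq:diff}, with any source $\mc R$, satisfies
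\begin{equation}\label{eq:en1}
\|W(t)\|_l\le C\big(\|W(0)\|_l+\sup\|\mc R\|_l\big),\qquad l\in\{m-1,m\}.
\end{equation}
If $r\in\{r_2,r_3\}$, then also
\begin{equation}\label{eq:en2}
\|W(t)\|_m\le e^{-t}\|W(0)\|_m+C\big(\|W(0)\|_{m-1}+\sup\|\mc R\|_m\big).
\end{equation}
\end{lemma}

\begin{proof}
Apply $\nabla^j$ to Eq.~\eqref{eq:diff} and pair the result with $\nabla^jW$. The boundary integrand is at most
$$ \big(r'-r+|k(t,0)|r+1+|h-I|\big)|\nabla^jW|^2 . $$
This is nonpositive for small $\delta$, because $r'\le r-\frac32$. The standard product and commutator estimates and Gronwall's inequality give \eqref{eq:en1}.

Now let $r\le3$. At top order the transport term $y\cdot\nabla$ contributes $(3-2m)\|\nabla^mW\|_0^2$ to the time derivative of $\|\nabla^mW\|_0^2$. The terms containing $k(t,0)$ or derivatives of $h$ contribute $O(\delta)\|W\|_m^2$. The term $M_1\nabla^mW$ contributes at most $C_0\|\nabla^mW\|_0^2$, where $C_0$ is independent of $m$. The remaining terms involve at most $m-1$ derivatives of $W$. If $m$ is large and then $\delta$ is small, we obtain
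$$ \tfrac d{dt}\|\nabla^mW\|_0^2\le-2\|\nabla^mW\|_0^2+C\|W\|_{m-1}^2+C\|\mc R\|_m^2 . $$
Together with \eqref{eq:en1} for $l=m-1$ this proves \eqref{eq:en2}.
\end{proof}

Taking $U'=Y$ in \eqref{eq:en1} and using a continuity argument, we see that
\begin{equation}\label{eq:finite}
\|U(t)-Y\|_m\le C(t_1)\big(\|U(0)-Y\|_m+\kappa+q\big)
\end{equation}
for $t\le t_1$, as long as $U$ exists, provided that the right side is small.

The linearized equation defines a strongly continuous semigroup $S(t)$ on $H^m(\B_3)$. Indeed, we may extend the coefficients and the data to $\R^3$, solve there and restrict. By \eqref{eq:en1} the result does not depend on the extension. Denote by $v\times Y$ the infinitesimal internal rotation of $Y$ about $v\in\R^3$, and let
$$ \mc Z=\{z\cdot\nabla Y+v\times Y:\ z,v\in\R^3\}. $$
Since $Y(y+e^tz)$ solves Eq.~\eqref{eq:red} for zero couplings, $S(t)$ multiplies $z\cdot\nabla Y$ by $e^t$. It leaves $v\times Y$ fixed.

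\begin{theorem}[Linear stability]\label{thm:linear}
Let $m\ge m_0$. There are a bounded projection $P$ onto $\mc Z$, which commutes with $S(t)$, and constants $C,c>0$ such that $\|S(t)(1-P)\|\le Ce^{-ct}$ for all $t\ge0$.
\end{theorem}

\begin{proof}
The embedding $H^m(\B_3)\subset H^{m-1}(\B_3)$ is compact. By \eqref{eq:en2} and Hennion's theorem \cite{He}, the essential spectral radius of $S(1)$ is at most $e^{-1}$. The generator of such a semigroup has only finitely many spectral points with $\Re s\ge0$. They are eigenvalues of finite algebraic multiplicity, and the semigroup decays exponentially on the complementary spectral subspace \cite[Section V.3]{EN}. Let $P$ be the corresponding Riesz projection. We have to show that its range, which contains $\mc Z$, is not larger. For $W(0)$ in this range, $W(t)$ is an exponential polynomial in $t$ with exponents in $\Re s\ge0$. In particular, any component that decays as $t\to\infty$ is zero.

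\emph{Step 1: Reduction to the Higgs field.} By \eqref{eq:sys}, the components $(k,N,E,B)$ of $W$ solve a closed system. Apart from $y\cdot\nabla$ it has constant coefficients, and every component is damped at rate at least $1$. The squared $L^2$ norms of their derivatives of order $j\ge1$ are thus $O(e^{(1-2j)t})$. Their values at the origin solve a damped ordinary differential equation with a decaying source. So these components decay and hence vanish. The same argument then applies to $A$. The component $h$ now solves $\partial_th+y\cdot\nabla h=-h(t,0)$, so it decays and vanishes too. Let $\psi$ be the Higgs component of $W$. Then $(\partial_t+y\cdot\nabla+1)(p-\nabla\psi)=0$, whence $p=\nabla\psi$. Also $p_0=\partial_t\psi+y\cdot\nabla\psi$. Thus $W$ is determined by $\psi$, and
\begin{equation}\label{eq:psi}
\partial_t^2\psi+(2y\cdot\nabla+3)\partial_t\psi+\mc H\psi=0 .
\end{equation}
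We first treat $Y=U_0$. Real solutions of Eq.~\eqref{eq:psi} satisfy
\begin{equation}\label{eq:flux}
\mc E'(t)=-2\int_{\partial\B_1}|\partial_t\psi|^2,\qquad \mc E(t)=\int_{\B_1}|\partial_t\psi|^2+Q(\psi(t)).
\end{equation}

\emph{Step 2: A mode $e^{st}\psi(y)$ with $\Re s\ge0$ which vanishes on $\partial\B_1$ is zero.} The eigenspace is finite--dimensional and invariant under rotations, so $\psi$ contains only finitely many spherical harmonics. The vector $u$ of their coefficients solves a linear system of ordinary differential equations which is regular for $\rho\ne0,1$. Near $\sigma=\rho-1=0$ this system has the form
$$ \sigma u''+(1+s)u'=O(|u|+|\sigma u'|). $$
We multiply by $|\sigma|^s$, integrate from $0$ and use that $u$ vanishes at $\sigma=0$. This gives $\sup_{|\sigma|\le a}|u'|\le Ca\sup_{|\sigma|\le a}|u'|$ for small $a$. Hence $u$ vanishes near $\rho=1$, and then everywhere.

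It follows that no nonzero element of the range of $P$ has $\psi=0$ on $\R\times\B_1$. Indeed, such elements form an invariant subspace, which would contain an eigenvector.

\emph{Step 3: Eigenvalues with $\Re s>0$.} The corresponding real solutions decay as $t\to-\infty$. By \eqref{eq:flux} they satisfy $\mc E(0)\le0$. In particular, $Q$ is negative definite on the span of the $\partial_i\Phi$. Suppose that such a solution has $\psi(0)\in\mc S$. By Proposition \ref{prop:Q}, $\partial_t\psi(0)=0$ and $\psi(0)=v\times\Phi$ on $\B_1$. We apply \eqref{eq:flux} and Gronwall's inequality to $\psi-v\times\Phi$ and find that it vanishes on $\B_1$ for $t\ge0$, hence for all $t$. Letting $t\to-\infty$ gives $v=0$, and then $W=0$ by Step 2. Since $\mc S$ has codimension three, the total multiplicity of these eigenvalues is at most three. The translations account for all of it.

\emph{Step 4: Eigenvalues with $\Re s=0$.} For $s\neq0$, pair the eigenvalue equation with $\psi$ in $L^2(\B_1)$ and take the imaginary part. This gives $\int_{\partial\B_1}|\psi|^2=0$, so $\psi=0$ by Step 2.

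If $\mc H\psi=0$, write $\psi=\psi_{\mc S}+z\cdot\nabla\Phi$ on $\B_1$ with $\psi_{\mc S}\in\mc S$. Then $0\le Q(\psi_{\mc S})=Q(z\cdot\nabla\Phi)$. Hence $z=0$ and $\psi=v\times\Phi$ on $\B_1$, and by Step 2 on $\B_3$.

A Jordan block would give a solution $t\psi_0+\psi_1$ with $\psi_0\neq0$, $\mc H\psi_0=0$ and $(2y\cdot\nabla+3)\psi_0+\mc H\psi_1=0$. Pairing the last equation with $\psi_0$ gives $\int_{\partial\B_1}|\psi_0|^2=0$, which contradicts Step 2.

If $Y$ is a vacuum, then $\mc H=-\Delta_*+2\lambda nn^{\mathsf T}$. Its form is nonnegative and vanishes only on the constants $v\times n$. Steps 2--4 apply with $\mc S$ equal to the whole space.
\end{proof}

\section{The nonlinear perturbation theory}

\subsection{Estimates for one time step}
Eq.~\eqref{eq:red} is quasilinear, so Duhamel's formula loses a derivative. We use the semigroup only for low frequencies and rely on \eqref{eq:en2} for high ones. A state is called \emph{equivariant} if it is invariant under simultaneous rotations of $y$, the frame indices and the internal indices.

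\begin{lemma}\label{lem:almost}
Let $m\ge m_0$ and $\eta>0$. For every sufficiently large $T$ there are $\delta,C>0$ with the following property. Let $U,U'$ be smooth solutions of Eq.~\eqref{eq:red} on $\{0\le t\le T,\ |y|\le r_2(t)\}$. Assume that their couplings, $\sup_t\|U'(t)-Y\|_{m+1}$ and $d=\|U(0)-U'(0)\|_{H^m(\B_2)}$ are at most $\delta$. Then there is $Z\in\mc Z$ with
$$ \|Z\|_m\le Cd,\qquad \|U(T)-U'(T)-Z\|_{H^m(\B_3)}\le\eta d+C\Delta . $$
If $Y=U_0$ and both solutions are equivariant, we may take $Z=0$.
\end{lemma}

\begin{proof}
Let $W=U-U'$. We extend $W(0)$ to $\R^3$ and mollify at a scale $\theta$. This gives $W(0)=W_1+W_2$ with
$$ \|W_1\|_m+\|W_2\|_m+\theta\|W_1\|_{m+1}+\theta^{-1}\|W_2\|_{m-1}\le C_1d, $$
where $C_1$ depends only on $m$. By \eqref{eq:finite}, $U$ remains $O_T(\delta)$--close to $Y$ in $H^m$. The operator in Eq.~\eqref{eq:diff} therefore differs from the linearization at $Y$ by $O_T(\delta)$, as a map from $H^{m+1}$ to $H^m$. Consequently $W-S(t)W_1$ solves Eq.~\eqref{eq:diff} with data $W_2$ and a source of size $O_T(\delta d/\theta+\Delta)$ in $H^m$. Set $Z=S(T)PW_1$. By \eqref{eq:en2} and Theorem \ref{thm:linear},
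$$ \|W(T)-Z\|_m\le C_2(e^{-T}+e^{-cT})d+C_T\big(\theta d+\delta d/\theta+\Delta\big), $$
with $C_2$ independent of $T$. We choose first $T$, then $\theta$, and then $\delta$.

In the equivariant case we average $Z$ over the rotation group. This preserves the estimates. The average is zero because $\mc Z$ is a sum of two copies of the standard representation.
\end{proof}

The term $Z$ can be removed by a change of observer and an internal rotation. In the rest of the paper, distances between states are measured in $H^m(\B_2)$ unless stated otherwise.

\begin{proposition}\label{prop:step}
Let $m\ge m_0$. There are $T\ge2$ and $\delta,C>0$ with the following property. Let $U'$ be a smooth stationary solution of Eq.~\eqref{eq:red} whose $h$--component equals $I$ at the origin and which satisfies $\|U'-Y\|_{H^{m+2}(\B_3)}\le\delta$. Consider a solution of Eq.~\eqref{eq:main} which exists in the Gaussian gauge on $[t,t+T]$, and an observer $x$. If $Y=U_0$, let $x$ be close to a pole and let $L(t)^{-1}$ be small. Assume that all couplings and $d=\|U_x(t)-U'\|_m$ are at most $\delta$. Then there are an observer $\tilde x$ and an internal rotation $O$ such that
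$$ \|O\,U_{\tilde x}(t+T)-U'\|_m\le\tfrac12d+C\Delta . $$
Moreover $|O-I|\le Cd$, and at time $t+T$ the observer $\tilde x$ has position $|y|\le Cd$ in the coordinates of $x$. If $Y$ is a vacuum, then $\tilde x=x$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:almost}, on $\B_3$ we have
$$ U_x(t+T)=U'+z\cdot\nabla Y+v\times Y+W',\qquad |z|+|v|\le C_Td,\quad\|W'\|_m\le\eta d+C_T\Delta . $$
If $Y$ is a vacuum we take $z=0$. Let $\tilde x$ be the observer at position $-z$, which uses the same chart as $x$. Let $O=\exp(-v\times\cdot\,)$. Elements of $\mc Z$ have no $h$--component, so the matrix in \eqref{eq:recenter} satisfies $|M-I|\le C_3(\delta|z|+\|W'\|_m)$. We expand $U'(-z+My)$ to first order, using its bound in $H^{m+2}$. The terms linear in $z$ and $v$ cancel up to $O(\delta(|z|+|v|))$. Hence
$$ \|O\,U_{\tilde x}(t+T)-U'\|_m\le C_4\|W'\|_m+C_T(\delta d+d^2). $$
The constants $C_3,C_4$ do not depend on $T$ or $\eta$ once $\delta$ is small. We take $\eta=1/(4C_4)$, then $T$ large and $\delta$ small. The vacua are related by internal rotations, so the same constants serve for all $Y$.
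\end{proof}

We now fix $m=m_0$, $\ell=m+2$, and $T,\delta$ as in Proposition \ref{prop:step}. We take $\delta$ so small that, by \eqref{eq:finite}, a state within $\delta$ of a vacuum satisfies $|k|\le\frac14$ and $|\phi|\ge\frac12$ on $\B_2$ for the next $T$ units of time.

\subsection{Global existence for the nonlinear problem}

\begin{proposition}\label{prop:global}
There is $R>0$ such that for every sufficiently small $\delta_1>0$ there are $t_0\geq\delta_1^{-1}$ and $\varepsilon>0$ with the following property. Let $\kappa,q\le\varepsilon$, and consider smooth data which satisfy the constraints and are $\varepsilon$--close to the reference data in $C^\ell$. Then the solution exists in the Gaussian gauge for all $t\ge0$, and $|k|\le\frac14$ for $t\ge t_0$. At time $t_0$ the states of the two poles are within $\delta_1$ of $U_0$, up to internal symmetries. At each time $t_n=t_0+nT$ there are two sets of $\gamma(t_n)$--diameter at most $8R$ outside of which the state of every observer is within $\delta$ of a vacuum.
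\end{proposition}

\begin{proof}
In the reference solution, the state of any observer satisfies $h-I,k,N=O(e^{-t})$ and
$$ \phi=\Phi(X),\qquad p_0=\tanh t\;X\cdot\nabla\Phi(X),\qquad X=X_0+\Pi y+O(e^{-t}). $$
Here $X_0=\cosh t\,(x_1,x_2,x_3)$ and $\Pi$ is a matrix of norm at most $1$. These estimates hold with all derivatives on bounded sets of $y$, uniformly in the observer. At the poles, $X_0=0$ and $\Pi=\pm I$. By Lemma \ref{lem:f} we can choose $R\ge3$ so that the translates $U_0(z+\cdot)$ with $|z|\ge R$, and the late reference states with $|X_0|\ge R$, are within $\delta/2$ of a vacuum. Put $R_1=3e^TR$ and fix an integer $j$ with $r_1(jT)\ge R_1+4$.

We claim that, as long as the solution exists at time $t_n$, there are observers $x_n^\pm$ with the following properties. Here (a) and (b) are understood up to internal symmetries, and $C$ does not depend on $n$ or $\delta_1$.
\begin{enumerate}
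\item[(a)] The state of $x_n^\pm$ at time $t_n$ is within $\delta_1$ of $U_0$. For $n\ge1$, the position of $x_n^\pm$ in the coordinates of $x_{n-1}^\pm$ at that time satisfies $|y|\le C\delta_1$.
\item[(b)] This state is within $C\delta_1$ of $U_0$ in $H^m(\B_{R_1+3})$.
\item[(c)] At time $t_n$, every observer outside the balls $|y|<2R$ around $x_n^+$ and $x_n^-$ has a state within $\delta$ of a vacuum.
\end{enumerate}
For $n\le j$ we let $x_n^\pm$ be the poles. The claim then holds for the reference solution with room to spare if $t_0$ is large. By continuous dependence it holds for our solution if $\varepsilon$ is small.

Let $n\ge j$. Proposition \ref{prop:step} with $U'=U_0$ and $\Delta=\kappa+q$ gives (a) for $n+1$, provided that $C\Delta\le\delta_1/2$. The new observer stays close to its pole, because $L^{-1}$ is small at time $t_0$ and shrinks by at least a factor $2$ in each step.

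For (b) we apply \eqref{eq:finite} with $r=r_1$ to the observer $x^\pm_{n+1-j}$ on the interval $[t_{n+1-j},t_{n+1}]$. By (a), the position of $x^\pm_{n+1}$ in its coordinates is $O(\delta_1)$. So \eqref{eq:recenter} gives (b). This argument uses only (a), and the constant does not grow with $n$.

An observer whose state is within $\delta$ of a vacuum at time $t_n$ has the same property at time $t_{n+1}$, by Proposition \ref{prop:step} with $\Delta=0$. Any other observer has position $|y|<2R$ relative to $x_n^+$ or $x_n^-$ at time $t_n$. Its position $z$ relative to the corresponding $x^\pm_{n+1}$ at time $t_{n+1}$ satisfies $|z|<R_1$. By (b) and \eqref{eq:recenter}, its state is within $O(\delta_1)$ of $U_0(z+\cdot)$ up to an internal symmetry. If $|z|\ge2R$ and $\delta_1$ is small, this state is within $\delta$ of a vacuum. This proves (c).

Between $t_n$ and $t_{n+1}$, and as long as the solution exists, we apply \eqref{eq:finite} to each observer covered by (c). We also apply it with $r=r_1$ to $x_{n-j}^\pm$, starting at time $t_{n-j}$, which covers all the remaining observers. Thus $|k|\le\frac14$ everywhere and all states are uniformly bounded in $H^m(\B_2)$. On a finite time interval the matrices $L$ and $L^{-1}$ are then uniformly bounded as well. So the frame and the unknowns of Eq.~\eqref{eq:sys} are bounded in $C^1$, and the solution continues for all time. The bound on the diameters follows from (b) and (c).
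\end{proof}

\subsection{Construction of the gravitating monopole}

\begin{lemma}\label{lem:constraints}
For small $\kappa\ge0$ and all $q$ there are smooth solutions of the constraint equations which converge to the reference data in $C^\infty$ as $\kappa\to0$. They are invariant under $O(3)$, acting simultaneously on $(x_1,x_2,x_3)$ and by internal symmetries.
\end{lemma}

\begin{proof}
Keep the reference data, but replace $\gamma_0$ by $\chi^4\gamma_0$. The momentum constraint and the Gauss constraint hold trivially. The Hamiltonian constraint is
$$ -8\Delta_{\gamma_0}\chi+6\chi=\big(6+2\kappa V(\phi)\big)\chi^5+\kappa|d\phi|_{\gamma_0}^2\chi . $$
Its linearization at $\chi=1$, $\kappa=0$ is $-8(\Delta_{\gamma_0}+3)$, whose kernel is spanned by $x_1,\dots,x_4$. This operator is invertible on $O(3)$--invariant functions which are even in $x_4$. The implicit function theorem and elliptic regularity complete the proof.
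\end{proof}

\begin{proposition}\label{prop:static}
For small $\kappa,q\ge0$, Eq.~\eqref{eq:red} has a smooth stationary solution $U_*$ on $\B_3$, with $h(0)=I$, which tends to $U_0$ in $H^{m+2}(\B_3)$ as $(\kappa,q)\to0$. It defines a solution of Eq.~\eqref{eq:main} with the properties in Theorem \ref{thm:main}(i).
\end{proposition}

\begin{proof}
The data from Lemma \ref{lem:constraints} have a global development by Proposition \ref{prop:global}. By uniqueness it is $O(3)$--invariant. Our choice of frame ensures that the state $U(t)$ of the north pole is equivariant on $\B_3$ at late times.

If $t_*$ is large and then $\kappa,q$ are small, $U(t_*)$ is as close to $U_0$ in $H^{m+3}$ as we wish. Apply the equivariant case of Lemma \ref{lem:almost} at the level $m+3$, with $U'=U_0$ and $\eta=\frac12$. The distances $d_n$ to $U_0$ after successive steps satisfy $d_{n+1}\le\frac12d_n+C(\kappa+q)$. Together with \eqref{eq:finite} this gives
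\begin{equation}\label{eq:limsup}
\limsup_{t\to\infty}\|U(t)-U_0\|_{H^{m+3}(\B_3)}\le C(\kappa+q).
\end{equation}
For small couplings we can therefore apply the same lemma at the level $m+2$ to $U$ and $U'=U(\cdot+s)$, now with $\Delta=0$. It shows that $\|U(t+s)-U(t)\|_{m+2}$ decays exponentially in $t$, uniformly for $s\ge0$. Hence $U(t)$ converges in $H^{m+2}(\B_3)$ to a stationary solution $U_*$, which tends to $U_0$ by \eqref{eq:limsup}.

To see that $U_*$ is smooth, apply $\nabla^l$ to Eq.~\eqref{eq:red} for $l>m+3$. The top order terms involving $k(t,0)$ and $\nabla h$ have coefficients $O(l(|k(t,0)|+|\nabla h|))$, and the other top order coefficients are bounded independently of $l$. As in Lemma \ref{lem:energy}, they are absorbed by the contribution $3-2l$ of the transport term. Thus, at late times,
$$ \tfrac d{dt}\|\nabla^lU\|_0^2\le-\|\nabla^lU\|_0^2+C_l(\|U\|_{l-1}). $$
By induction, $U$ is bounded in every $H^l(\B_3)$, so it converges in $C^\infty$. The metric \eqref{eq:metric} and the matter fields built from $U_*$ are smooth limits of solutions of Eq.~\eqref{eq:main}. They therefore form a solution.

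This solution is $t$--independent and $O(3)$--invariant. Invariance under $SO(3)$ gives $\phi_*=f_*\omega$ and shows that $A_*$ is a combination of $\omega\,d\rho$, $d\omega$ and $\omega\times d\omega$ with radial coefficients. Invariance under $-I$ removes the first two terms. The radial function $g_*(\partial_t,\partial_t)$ is $C^1$--close to $\rho^2-1$. So it has exactly one zero, which is simple and close to $1$. Inside this horizon, adding a function of $\rho$ to $t$ brings the solution into static form.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}
Choose a small $\delta_1\le\delta/2$, and then $t_0$ and $\varepsilon$ as in Proposition \ref{prop:global}. Choose $\varepsilon'\le\min\{\varepsilon,\delta\}$ so small that Proposition \ref{prop:static} applies, that $\|U_*-U_0\|_{H^{m+2}(\B_3)}\le\delta_1$, and that the data of Lemma \ref{lem:constraints} are $\varepsilon$--close to the reference data. This gives (i) and (ii). The reference data are invariant under time reversal, so it suffices to prove (iii) towards the future.

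By Proposition \ref{prop:global}, the solution exists on $[0,\infty)\times\Sp^3$, and $K\ge\frac34I$ for $t\ge t_0$. Along a future inextendible causal geodesic, $t$ tends to infinity. If $\xi$ is the spatial part of its velocity, then $\ddot t=-K(\xi,\xi)\le0$ for $t\ge t_0$. Hence $\dot t$ is bounded and the geodesic is complete. The same holds in the past, and a causally geodesically complete development is maximal.

Start from either pole at time $t_0$. After an internal symmetry, its state is within $2\delta_1\le\delta$ of $U_*$. We apply Proposition \ref{prop:step} repeatedly with $U'=U_*$, so that $\Delta=0$. This produces observers $x_n$ and internal symmetries $O_n$ with
$$ \|O_nU_{x_n}(t_n)-U_*\|_m\le2^{1-n}\delta_1,\qquad |O_{n+1}-O_n|\le C2^{-n}\delta_1 . $$
Let $L_n$ be the matrix $L(t_n)$ of the observer $x_n$. By $K\ge\frac34I$ and \eqref{eq:recenter},
$$ |L_{n+1}\xi|\ge2|L_n\xi|\quad\text{for all }\xi\in\R^3,\qquad |L_{n+1}(x_{n+1}-x_n)|\le C2^{-n}\delta_1 . $$
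It follows that $x_n$ converges to a point $x$ near the pole, and that $|L_n(x-x_n)|\le C2^{-n}$. The $O_n$ converge to some $O$ at the same rate. By \eqref{eq:en1} with $r=r_2$, the state $O_nU_{x_n}(t)$ is within $C2^{-n}$ of $U_*$ in $H^m(\B_3)$ for $t_{n+1}\le t\le t_{n+2}$. During this time $x$ has position $O(2^{-n})$ in the coordinates of $x_n$. By \eqref{eq:recenter},
$$ \|O\,U_x(t)-U_*\|_{H^m(\B_2)}\le C2^{-t/T}. $$
Since $m\ge6$, Sobolev embedding and Eqs.~\eqref{eq:red} and \eqref{eq:metric} show that the solution approaches $(g_*,A_*,\phi_*)$ along $x$. The two poles give two distinct points $x^\pm$.

Now let $x\ne x^\pm$. Since $K\ge\frac34I$, the mutual $\gamma(t)$--distances of $x$, $x^+$ and $x^-$ tend to infinity. Also $\phi(t,x^\pm)\to0$. For large $n$, the points $x^+$ and $x^-$ therefore lie in the two exceptional sets of Proposition \ref{prop:global}, one in each, and $x$ lies in neither. So $U_x(t_n)$ is within $\delta$ of a vacuum. We iterate Proposition \ref{prop:step} with this vacuum as $U'$ and with $\Delta=0$. The observer does not change, and the rotations converge geometrically. As before, $U_x(t)$ converges exponentially to a vacuum. This proves (iii). \qed

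\medskip
It remains to justify the first comment after the theorem. Along a causal curve $(t,x(t))$, the velocity $\dot x(s)$ has $\gamma(t)$--length at most $e^{-3(s-t)/4}$ for $s\ge t\ge t_0$. Hence $x(t)$ converges to a point $x$, and its $\gamma(t)$--distance from $x$ is at most $\frac43$. Every point in the causal past of the curve lies on a causal curve with the same limit. Since $h$ is close to $I$ in the state of $x$, this past is contained in $\{|y|\le2\}$ at late times.

\end{document}
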